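\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,cite}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\hvol}{\widehat{\vol}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]

\title{\textbf{Characterizing volume via curves through general points}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For complex projective varieties of any dimension, we prove Xiao's conjecture that the mobility of a curve class equals its intersection-theoretic volume. The same method recovers the volume of a divisor from its degrees on irreducible curves through many general points. As a consequence, in every codimension, complete intersections have asymptotically the least degree among cycles through general points.
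\end{abstract}

\tableofcontents

\section{Introduction}
Unless stated otherwise, varieties are integral and defined over $\mathbb{C}$, and $X$ is a projective variety of dimension $n\geq 2$. We write $y_+=\max(y,0)$. The volume of a Cartier divisor $D$ on $X$ is
$$\vol(D)=\limsup_{m\rightarrow\infty}\frac{h^0(X,mD)}{m^n/n!},$$
and it extends to a continuous function on $N^1(X,\mathbb{R})$. Starting from the cone duality of \cite{BDPP13}, Xiao \cite{Xia15} attached to a movable curve class $\gamma$ on a smooth $X$ the number
$$\mathfrak{M}(\gamma)=\inf_{\alpha\ \mathrm{big}}\Big(\frac{\alpha\cdot\gamma}{\vol(\alpha)^{1/n}}\Big)^{\frac{n}{n-1}}.$$
He proved that $\vol(\alpha)$ is the infimum of $(\alpha\cdot\gamma)_+^n$ over the movable classes with $\mathfrak{M}(\gamma)=1$. This led him to define the volume of an arbitrary curve class by
$$\hvol(\gamma)=\inf_{A\ \mathrm{ample}}\Big(\frac{(A\cdot\gamma)_+}{\vol(A)^{1/n}}\Big)^{\frac{n}{n-1}}.$$

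Both functionals are built from the volume of divisors, and one would like to know what they say about the curves themselves. The candidate answer is the mobility, proposed in \cite{DELV11} and developed by Lehmann \cite{Leh13, Leh16}.

\begin{definition}
Let $\alpha$ be an integral numerical class of $k$-cycles on $X$, with $k<n$. The mobility count $\mc(\alpha)$ is the largest $b$ such that $b$ general points of $X$ lie on an effective cycle of class $\alpha$ (it is zero if there is no effective cycle). The mobility of $\alpha$ is
$$\mob(\alpha)=\limsup_{m\rightarrow\infty}\frac{\mc(m\alpha)}{m^{\frac{n}{n-k}}/n!}.$$
\end{definition}

Lehmann showed that $\mob$ extends continuously to real classes. For curve classes on smooth varieties, Xiao proved $\mob\leq n!\,2^{4n+1}\,\hvol$ and conjectured that $\mob=\hvol$ (see Theorem 1.3 and Conjecture 3.1 of \cite{Xia15}). Lehmann and Xiao \cite{LX19} then obtained
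$$\hvol\leq\mob\leq n!\,\hvol,$$
and reduced the conjecture to the equality $\mob(A^{n-1})=A^n$ for ample $A$. For $\PP^3$ this equality is the asymptotic form of a conjecture of Perrin \cite{Per87}; see also Theorem 6.3 of \cite{Leh16} for bounds in that case. Our main result proves Xiao's conjecture in all dimensions. It allows singularities, and it comes with an explicit error term.

\begin{theorem}
\label{thm main}
Let $X$ be an $n$-dimensional projective variety. Then
$$\mob(\gamma)=\hvol(\gamma)$$
for every $\gamma\in N_1(X,\mathbb{R})$. Moreover, if $H$ is very ample and $\gamma$ is an integral pseudo-effective class, then
\begin{equation}
\label{eq main}
\mc(\gamma)\leq\frac{\hvol(\gamma)}{n!}+\frac{n+1}{2}\,H\cdot\gamma.
\end{equation}
\end{theorem}

In particular $\mob^{\frac{n-1}{n}}$ is concave on the pseudo-effective cone $\overline{NE}$, which is the case of curves in Conjecture 6.20 of \cite{Leh13}.

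For irreducible curves the estimate holds with $\mathfrak{M}$ in place of $\hvol$. This allows us to replace the normalization $\mathfrak{M}(\gamma)=1$ in Xiao's characterization, which itself involves $\vol$, by a count of points. Let $\mathcal{M}_b$ be the set of classes of families of irreducible curves through $b$ general points (see Definition \ref{def connecting}).

\begin{theorem}
\label{thm divisor}
Let $X$ be an $n$-dimensional smooth projective variety. Then for every $\alpha\in N^1(X,\mathbb{R})$ we have
$$\vol(\alpha)=\lim_{b\rightarrow\infty}\ \inf_{\gamma\in\mathcal{M}_b}\frac{(\alpha\cdot\gamma)_+^n}{(n!\,b)^{n-1}}.$$
\end{theorem}

On projective space we also get the second term of the mobility count at the complete intersection degrees.

\begin{theorem}
\label{thm projective}
Let $\ell$ be the class of a line in $\PP^n$. For every integer $d\geq((n+1)!)^{n-1}$ we have
$$\mc(d\ell)\leq\frac{1}{n!}\Big(d^{\frac{1}{n-1}}+\frac{n+1}{2}\Big)^n.$$
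In particular, as the integer $k$ tends to infinity,
$$\mc(k^{n-1}\ell)=\binom{k+n}{n}+O(k^{n-2}).$$
\end{theorem}

Finally, the case of curves controls cycles of every dimension. We obtain an inequality of Khovanskii-Teissier type, and the mobility of complete intersection classes asked for in Question 7.1 of \cite{Leh13}.

\begin{theorem}
\label{thm cycles}
Let $X$ be an $n$-dimensional projective variety and let $1\leq k<n$. For every pseudo-effective $\alpha\in N_k(X,\mathbb{R})$ and all nef classes $A_1,\dots,A_k\in N^1(X,\mathbb{R})$ we have
$$\alpha\cdot A_1\cdots A_k\geq\mob(\alpha)^{\frac{n-k}{n}}\prod_{i=1}^k(A_i^n)^{\frac1n}.$$
Moreover, $\mob(A^{n-k})=A^n$ for every nef class $A$.
\end{theorem}

Let us explain where the factor $n!$ is gained. Take a general curve in a family through $b$ general points. Let $Q$ be the semistable quotient of least slope of its normal bundle, say of rank $r$ and slope $\mu$. Then $h^0(Q)\geq rb$, and filtering sections by their order of vanishing along the curve gives $\mu\leq\hvol$. The elementary bound $h^0(Q)\leq r(\mu+1)$ only recovers $\mob\leq n!\,\hvol$. We reduce modulo a large prime $p$ and pull $Q$ back by the Frobenius morphism of $X$. Up to a bounded twist of $Q$, this multiplies the number of sections by at least $p^n$. The new sheaf lives on a thickening of the curve in all $n-1$ normal directions, and the same filtration shows that it has at most about $rp^n\mu/n!$ sections.

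The ingredients have a history. Counting sections along a subvariety with ample normal bundle goes back to Hartshorne \cite{Har68}, and underlies the algebraicity criteria of \cite{Bos01} and \cite{BM16}. In characteristic $p$ our filtration is a variant of the canonical filtration studied in \cite{Sun08}. Normalized numbers of sections of Frobenius pull-backs are used in Hilbert-Kunz theory \cite{Tri18} and in the study of slope inequalities \cite{Zha15}. An asymptotic estimate for sections on Frobenius thickenings also appears, for a different purpose, in Section 5 of the recent preprint \cite{Deg26}.

\section{Counting sections along a curve}

\subsection{Technical preliminaries}

\subsubsection{Vector bundles on curves}

Let $C$ be a smooth connected projective curve of genus $g$. We denote by $\mu_{\min}(E)$ and $\mu_{\max}(E)$ the extreme slopes of the Harder-Narasimhan filtration of a vector bundle $E$ on $C$. By Serre duality, $E$ is globally generated if $\mu_{\min}(E)\geq 2g$. Over $\mathbb{C}$, tensor products of semistable bundles are semistable (see Section 6.4 of \cite{Laz04}), and therefore
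\begin{equation}
\label{eq sym}
\mu_{\min}(\Sym^jE)\geq j\,\mu_{\min}(E).
\end{equation}
The next lemma holds over any algebraically closed field.

\begin{lemma}
\label{lemma h0}
Let $E$ be a vector bundle of rank $r$ on $C$, and let $c\in\mathbb{R}$. If all invertible subsheaves of $E$ have degree at most $c$, then $h^0(E)\leq r(c+1)_+$.
\end{lemma}

\begin{proof}
If $c<0$, there is no non-zero section. Otherwise, no non-zero section vanishes to order $\lfloor c\rfloor+1$ at a given point, so $h^0(E)\leq r(\lfloor c\rfloor+1)$.
\end{proof}

We will also need the following Riemann sum. If $\mu>0$ and $D_m=mD+O(1)$ with $D\in\mathbb{R}$, then
\begin{equation}
\label{eq sum}
\lim_{m\rightarrow\infty}\frac{1}{m^n}\sum_{j\geq0}\binom{j+n-2}{n-2}(D_m-j\mu)_+
=\int_0^\infty\frac{y^{n-2}(D-y\mu)_+}{(n-2)!}\,dy
=\frac{D_+^n}{n!\,\mu^{n-1}}.
\end{equation}

\subsubsection{Order of vanishing along a curve}

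Here the ground field is algebraically closed of any characteristic. Let $X$ be smooth and projective, and let $f:C\rightarrow X$ be a morphism whose differential is not identically zero. Then
$$N^*:=\ker(f^*\Omega_X\rightarrow\Omega_C)$$
is a subbundle of rank $n-1$. Its dual $N$ is a quotient of $f^*T_X$, which we call the normal bundle of $f$. We do not assume that $f$ is an immersion.

Consider a coherent sheaf $\mathcal{F}$ on $X$ with an integrable connection $\nabla$, a vector bundle $G$ on $C$ with a connection $\nabla^C$, and an $\OO_X$-linear map $\rho:\mathcal{F}\rightarrow f_*G$. We assume that $\rho$ respects the connections. In \'etale coordinates $z_1,\dots,z_n$ this means that
\begin{equation}
\label{eq horizontal}
\nabla^C(\rho(\theta))=\sum_{i=1}^n\rho(\nabla_{\partial/\partial z_i}\theta)\otimes d(f^*z_i)
\end{equation}
for all local sections $\theta$ of $\mathcal{F}$.

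Let $L$ be a line bundle on $X$. We say that $\sigma\in H^0(X,\mathcal{F}\otimes L)$ has order at least $j$ if, in every local trivialization of $L$,
$$\rho(\nabla_{\xi_1}\cdots\nabla_{\xi_i}\sigma)=0$$
for all $0\leq i<j$ and all local vector fields $\xi_1,\dots,\xi_i$.

\begin{lemma}
\label{lemma filtration}
If no non-zero section of $\mathcal{F}\otimes L$ has infinite order, then
$$h^0(X,\mathcal{F}\otimes L)\leq\sum_{j\geq0}h^0\big(C,G\otimes f^*L\otimes(\Sym^jN)^*\big).$$
\end{lemma}

\begin{proof}
Let $W^j$ be the space of sections of order at least $j$. For $\sigma\in W^j$, consider the expression
$$s_j(\sigma)(\xi_1,\dots,\xi_j)=\rho(\nabla_{\xi_1}\cdots\nabla_{\xi_j}\sigma).$$
By integrability, interchanging two adjacent vector fields changes it by a term with $j-1$ derivatives. By the Leibniz rule, multiplying $\sigma$ or one of the $\xi_i$ by a function multiplies it by the same function, up to terms with fewer than $j$ derivatives. All these extra terms vanish, since $\sigma\in W^j$. Thus $s_j(\sigma)$ is a globally defined symmetric $j$-linear form on $f^*T_X$ with values in $G\otimes f^*L$.

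For $j\geq1$, apply (\ref{eq horizontal}) to $\theta=\nabla_{\xi_2}\cdots\nabla_{\xi_j}\sigma$. As $\rho(\theta)=0$, the section $s_j(\sigma)(\,\cdot\,,\xi_2,\dots,\xi_j)$ of $G\otimes f^*L\otimes f^*\Omega_X$ maps to zero in $G\otimes f^*L\otimes\Omega_C$. So $s_j(\sigma)$ factors through $N$ in its first argument, and by symmetry in all of them. We obtain a linear map
$$s_j:W^j\rightarrow H^0\big(C,G\otimes f^*L\otimes(\Sym^jN)^*\big)$$
with kernel $W^{j+1}$. Since $\bigcap_jW^j=0$, the lemma follows.
\end{proof}

\subsection{Normal bundle and volume}

For the rest of this section, $X$ is a smooth complex projective variety and $f:C\rightarrow X$ is a non-constant morphism such that
$$\mu:=\mu_{\min}(N)>0.$$
Put $\gamma=f_*[C]$. The first application of Lemma \ref{lemma filtration} is the argument of \cite{Har68, Bos01}, with the constant made explicit.

\begin{proposition}
\label{prop slope}
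For every $\alpha\in N^1(X,\mathbb{R})$ we have $\mu^{n-1}\vol(\alpha)\leq(\alpha\cdot\gamma)_+^n$.
\end{proposition}

\begin{proof}
By homogeneity and continuity, we may assume that $\alpha$ is the class of a line bundle $L$. Take $\mathcal{F}=\OO_X$ and $G=\OO_C$ with their trivial connections, and $\rho=f^*$. A section of $L^m$ of infinite order has zero Taylor series at the points of $f(C)$, so it is zero. By (\ref{eq sym}), Lemma \ref{lemma h0} and Lemma \ref{lemma filtration},
$$h^0(X,L^m)\leq\sum_{j\geq0}\binom{j+n-2}{n-2}(m\,\alpha\cdot\gamma+1-j\mu)_+.$$
We conclude by (\ref{eq sum}).
\end{proof}

\subsection{An estimate via Frobenius}

We now prove a bound of the same shape for bundles which are defined only on $C$. Fix a morphism $\pi:X\rightarrow\PP^n$ which is \'etale at some point of $f(C)$, and put
$$H=\pi^*\OO(1),\qquad d=H\cdot\gamma>0,\qquad\tau=\frac{n+1}{2}.$$
Let $Q$ be a vector bundle of rank $r\geq1$ on $C$, and write $Q(i)=Q\otimes f^*H^i$. Let $\varphi:\mathbb{R}\rightarrow\mathbb{R}$ be the piecewise linear interpolation of $i\mapsto h^0(C,Q(i))$.

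A base point free pencil in $|f^*H|$ defines a map $C\rightarrow\PP^1$ of degree $d$. The direct image of $Q$ splits as $\bigoplus_{i=1}^{rd}\OO(e_i)$, so
$$\varphi(t)=\sum_{i=1}^{rd}(e_i+t+1)_+.$$
Hence $\varphi$ is convex, non-decreasing and $rd$-Lipschitz.

\begin{theorem}
\label{thm frobenius}
Let $\nu=\mu_{\max}(Q)$. For every $t\in\mathbb{R}$ we have
$$\varphi(t)\leq r\,\frac{\big(\nu+(t+\tau)d\big)_+^n}{n!\,\mu^{n-1}}.$$
\end{theorem}

\begin{proof}
We proceed in four steps.

\medskip
\noindent\emph{Step 1: reduction modulo $p$.}
Fix a point $y\in C$ and a positive integer $l$. Put
$$u=\lfloor l\mu\rfloor-2g,\qquad v=\lceil l\nu\rceil+2g,$$
where $l$ is so large that $u>0$. By (\ref{eq sym}), for a suitable integer $c$ the bundles
\begin{equation}
\label{eq generated}
\Sym^l(N)(-uy),\qquad\Sym^l(Q^*)(vy),\qquad\Sym^i(N)(cy)\quad(0\leq i<l)
\end{equation}
are all globally generated.

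Spread out $X,C,f,\pi,Q,N$ and $y$ over a finitely generated subring $R\subset\mathbb{C}$. After inverting an element of $R$, the following holds on every geometric fibre:
\begin{itemize}
\item $X$ and $C$ are smooth, connected and projective;
\item the differential of $f$ is non-zero, and $N$ is the normal bundle of $f$;
\item $\pi$ is \'etale at some point of $f(C)$;
\item the finitely many bundles (\ref{eq generated}) are globally generated.
\end{itemize}
By semicontinuity, on every such fibre we have $h^0(Q(i))\geq\varphi(i)$ for all $i\in\mathbb{Z}$. The ring $R$ has residue fields of arbitrarily large characteristic $p$. We work over the algebraic closure of one of them, with unchanged notation. The function $\varphi$ remains the one defined over $\mathbb{C}$.

\medskip
\noindent\emph{Step 2: the Frobenius pull-back.}
Let $F_X$ and $F_C$ be the absolute Frobenius morphisms, and put
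$$\mathcal{F}=F_X^*f_*Q,\qquad G=F_C^*Q.$$
Local sections of $\mathcal{F}$ are sums of tensors $h\otimes q$, with $h\in\OO_X$ and $q\in f_*Q$, subject to $hw^p\otimes q=h\otimes(f^*w)q$ for $w\in\OO_X$. Derivations kill $p$-th powers, so the formulas
$$\nabla_\xi(h\otimes q)=\xi(h)\otimes q,\qquad\rho(h\otimes q)=f^*h\cdot F_C^*q$$
define an integrable connection on $\mathcal{F}$ and an $\OO_X$-linear map $\rho:\mathcal{F}\rightarrow f_*G$. We give $G$ its canonical connection, for which the sections $F_C^*q$ are horizontal. Then (\ref{eq horizontal}) is the chain rule.

Let $U\subset X$ be an affine open set with \'etale coordinates $z_1,\dots,z_n$. The monomials $z^a$ with $0\leq a_i<p$ form a basis of $\OO(U)$ over its subring of $p$-th powers. Hence every section of $\mathcal{F}$ over $U$ has a unique expression
\begin{equation}
\label{eq basis}
\sigma=\sum_{a\in\{0,\dots,p-1\}^n}z^a\otimes q_a,\qquad q_a\in Q(f^{-1}U).
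\end{equation}
If $\sigma\neq0$, choose $a$ with $q_a\neq0$ and with $|a|=\sum a_i$ maximal. Applying $\nabla_{\partial/\partial z_i}$ exactly $a_i$ times for each $i$, and then $\rho$, we get
$$a_1!\cdots a_n!\,F_C^*q_a\neq0.$$
Thus the hypothesis of Lemma \ref{lemma filtration} holds for every line bundle $L$. We take
$$L=H^s,\qquad s=\lceil p(t+\tau)\rceil.$$

\medskip
\noindent\emph{Step 3: the lower bound.}
We claim that
\begin{equation}
\label{eq lower}
h^0(X,\mathcal{F}\otimes L)\geq p^n\varphi(t).
\end{equation}
Let $x_0,\dots,x_n\in H^0(X,H)$ be the sections defining $\pi$. Let $I$ be the set of $a\in\{0,\dots,p-1\}^{n+1}$ such that $|a|\equiv s\pmod p$, and put $i(a)=(s-|a|)/p$ for $a\in I$. A section $q_a$ of $Q(i(a))$ is a section of $f_*Q\otimes H^{i(a)}$, so $F_X^*q_a$ is a section of $\mathcal{F}\otimes H^{s-|a|}$. This gives a $p$-linear map
$$\bigoplus_{a\in I}H^0\big(C,Q(i(a))\big)\rightarrow H^0(X,\mathcal{F}\otimes L),\qquad(q_a)\mapsto\sum_{a\in I}x^aF_X^*q_a.$$

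This map is injective. Indeed, after renumbering the $x_i$, there is an affine open set $U$ meeting $f(C)$ on which $x_0\neq0$ and $\pi$ is \'etale. The functions $z_i=x_i/x_0$ are \'etale coordinates on $U$, and an element of $I$ is determined by $(a_1,\dots,a_n)$. If the sum vanishes, the uniqueness in (\ref{eq basis}) shows that each $q_a$ vanishes on $f^{-1}U$, and hence on $C$.

The ground field is perfect, so we get $h^0(X,\mathcal{F}\otimes L)\geq\sum_{a\in I}\varphi(i(a))$. The set $I$ has $p^n$ elements, and on $I$ each coordinate is equidistributed in $\{0,\dots,p-1\}$. The average of $i(a)$ is therefore
$$\frac{s}{p}-\tau\,\frac{p-1}{p}\geq t.$$
Since $\varphi$ is convex and non-decreasing, Jensen's inequality gives (\ref{eq lower}).

\medskip
\noindent\emph{Step 4: the upper bound.}
If $P$ is a line subbundle of $G$, then $P^{-l}(pvy)$ is a quotient of the globally generated bundle $F_C^*\big(\Sym^l(Q^*)(vy)\big)$. So every invertible subsheaf of $G$ has degree at most $pv/l$.

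Next write $j=el+i$ with $0\leq i<l$. The bundle $\Sym^jN$ is a quotient of $(\Sym^lN)^{\otimes e}\otimes\Sym^iN$, so $\Sym^j(N)((c-eu)y)$ is globally generated. Dually, $(\Sym^jN)^*$ embeds in a direct sum of copies of $\OO_C((c-eu)y)$. Thus any invertible subsheaf of $G\otimes f^*L\otimes(\Sym^jN)^*$ maps non-trivially to $G\otimes f^*L((c-eu)y)$, and its degree is at most
$$\frac{pv}{l}+sd+c-eu\leq\frac{pv}{l}+sd+c+u-\frac{ju}{l}.$$
Combining (\ref{eq lower}) with Lemmas \ref{lemma h0} and \ref{lemma filtration}, we find
$$p^n\varphi(t)\leq r\sum_{j\geq0}\binom{j+n-2}{n-2}\Big(\frac{pv}{l}+sd+c+u+1-\frac{ju}{l}\Big)_+.$$
This holds for arbitrarily large $p$, while $l,u,v,c$ are fixed. By (\ref{eq sum}),
$$\varphi(t)\leq r\,\frac{\big(v/l+(t+\tau)d\big)_+^n}{n!\,(u/l)^{n-1}}.$$
Finally let $l\rightarrow\infty$, so that $u/l\rightarrow\mu$ and $v/l\rightarrow\nu$.
\end{proof}

\begin{example}
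Let $C\subset\PP^n$ be a smooth complete intersection of $n-1$ hypersurfaces of degree $k$, and let $Q=\OO_C(k)$. Then $d=k^{n-1}$ and $\mu=\nu=k^n$. For $t=0$ the theorem reads
$$\binom{k+n}{n}-(n-1)\leq\frac{(k+\tau)^n}{n!}.$$
As polynomials in $k$, the two sides have the same two leading terms. So neither the factor $n!$ nor the constant $\tau$ in Theorem \ref{thm frobenius} can be improved.
\end{example}

\section{Mobility of 1-cycles}

\subsection{Families through general points}

We borrow the following terminology from \cite{CLM26}.

\begin{definition}
\label{def connecting}
Let $X$ be a smooth projective variety and let $b\geq1$. Let $\mathcal{C}\rightarrow S$ be a smooth projective family of connected curves over a smooth variety, with a morphism $\mathcal{C}\rightarrow X$ which maps each fibre birationally onto its image. The family is called $b$-connecting if the induced map from the $b$-fold fibre product $\mathcal{C}\times_S\cdots\times_S\mathcal{C}$ to $X^b$ is dominant. We denote by $\mathcal{M}_b\subset N_1(X,\mathbb{R})$ the set of classes of the curves in such families.
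\end{definition}

The fibre product is irreducible, so we are free to shrink $S$. The curves of the family cover a dense subset of $X$, so the classes in $\mathcal{M}_b$ are non-negative on pseudo-effective divisors.

The first lemma reduces the mobility count to connecting families.

\begin{lemma}
\label{lemma components}
Let $\psi:X'\rightarrow X$ be a projective resolution, and let $\gamma$ be an integral curve class on $X$ with $b=\mc(\gamma)\geq1$. Then there are positive integers $b_i$ with $\sum b_i=b$, and $b_i$-connecting families on $X'$ with classes $\gamma_i$, such that $\gamma-\sum\psi_*\gamma_i$ is effective.
\end{lemma}

\begin{proof}
The effective cycles of class $\gamma$ are parametrized by finitely many components of the Chow variety. After stratifying and passing to finite covers, they are the members of finitely many families $\sum a_iU_i$. Here the $a_i$ are positive integers, and each $U_i\subset S\times X$ is a flat family of integral curves over a smooth variety $S$. For one of these families, some product $U_{i_1}\times_S\cdots\times_SU_{i_b}$ dominates $X^b$.

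Let $b_i$ be the number of occurrences of $i$ among $i_1,\dots,i_b$, and discard the indices with $b_i=0$. The $b_i$-fold fibre product of $U_i$ is irreducible and dominates $X^{b_i}$. In particular $U_i$ dominates $X$, so it has a strict transform in $S\times X'$. After shrinking $S$, the normalization of this strict transform is a $b_i$-connecting family.
\end{proof}

The second lemma records the standard examples.

\begin{lemma}
\label{lemma linear}
Let $D$ be a very ample divisor on $X$, and let $1\leq b\leq h^0(X,D)-n$.\\
(1) The members of $|D|$ through $b$ general points have only finitely many common points.\\
(2) If $X$ is smooth, then the smooth complete intersections of $n-1$ members of $|D|$ form a $b$-connecting family.
\end{lemma}

\begin{proof}
Embed $X$ by $|D|$. A general linear subspace of codimension $n$ meets $X$ in a finite set which spans it, and hence contains $h^0(X,D)-n$ independent points of $X$. So there are $b$ independent points of $X$ whose span meets $X$ in a finite set. This is an open condition on $X^b$, which proves (1).

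For (2), consider the pairs formed by $b$ independent points of $X$ and a linear subspace of codimension $n-1$ containing them. They form an irreducible variety dominating $X^b$. By Bertini's theorem and the previous paragraph, the pairs for which the subspace cuts out a smooth connected curve form a non-empty open subset. This subset still dominates $X^b$.
\end{proof}

We now apply the results of Section 2. Recall that $\tau=(n+1)/2$.

\begin{proposition}
\label{prop connecting}
Let $X$ be an $n$-dimensional smooth projective variety, let $\pi:X\rightarrow\PP^n$ be a surjective morphism, and put $H=\pi^*\OO(1)$. Let $\gamma\in\mathcal{M}_b$ and $d=H\cdot\gamma$. Then
\begin{equation}
\label{eq irreducible}
b\leq\frac{\mathfrak{M}(\gamma)}{n!}+\tau d.
\end{equation}
More precisely, if $b\geq2$, then there is a number $\mu$ with $0<\mu\leq\mathfrak{M}(\gamma)$ such that
\begin{equation}
\label{eq two bounds}
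b\leq\frac{\mu}{n!}+\tau d\qquad\text{and}\qquad b\leq\frac{(\mu+\tau d)^n}{n!\,\mu^{n-1}}.
\end{equation}
\end{proposition}

\begin{proof}
Let $f:C\rightarrow X$ be the member of the family over a general point $s\in S$, and let $N$ be its normal bundle. The curve $f(C)$ meets the dense open set where $\pi$ is \'etale. In particular $d\geq1$, which settles the case $b=1$. Assume $b\geq2$.

We begin with a standard argument (compare with Section 1 of \cite{CLM26}). Differentiating $\mathcal{C}\rightarrow X$ gives a linear map $T_sS\rightarrow H^0(C,N)$. For general points $y_1,\dots,y_b\in C$, the map from the fibre product to $X^b$ is a submersion at $(s,y_1,\dots,y_b)$, by generic smoothness. Dividing by the directions tangent to $C$, we see that the composition
$$T_sS\rightarrow H^0(C,N)\rightarrow\bigoplus_{i=1}^bN|_{y_i}$$
is surjective.

Let $Q$ be the last quotient of the Harder-Narasimhan filtration of $N$, and let $r$ be its rank. It is semistable of slope $\mu=\mu_{\min}(N)$, and $H^0(C,Q)\rightarrow\bigoplus Q|_{y_i}$ is surjective. Thus $h^0(Q)\geq rb$, and Lemma \ref{lemma h0} gives $\mu\geq b-1>0$. By Proposition \ref{prop slope} we have $\mu\leq\mathfrak{M}(\gamma)$.

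Now apply Theorem \ref{thm frobenius} to $Q$, with $\nu=\mu$. Taking $t=0$ gives the second inequality in (\ref{eq two bounds}). Taking $t=-\tau$ and using that $\varphi$ is $rd$-Lipschitz, we get
$$rb\leq\varphi(0)\leq\varphi(-\tau)+r\tau d\leq r\Big(\frac{\mu}{n!}+\tau d\Big).$$
This is the first inequality, and it implies (\ref{eq irreducible}).
\end{proof}

\subsection{Equality of mobility and volume}

The inequality $\hvol\leq\mob$ is due to Lehmann and Xiao. It follows from two results, both valid on any projective variety.

\begin{itemize}
\item[(A)] (see \cite{Leh16}) The mobility extends to a continuous function on $N_k(X,\mathbb{R})$, homogeneous of degree $n/(n-k)$. If $B\in N^1(X,\mathbb{R})$ is nef and big and $\alpha-B^{n-k}$ is pseudo-effective, then $\mob(\alpha)\geq B^n$.
\item[(B)] (see \cite{LX16}) The function $\hvol$ vanishes outside the interior of $\overline{NE}$. Every interior point can be written as $\gamma=B^{n-1}+\zeta$, with $B$ nef and big, $\zeta$ pseudo-effective and $\hvol(\gamma)=B^n$.
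\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm main}]
We first prove (\ref{eq main}). We may assume $b=\mc(\gamma)\geq1$. Take $\psi:X'\rightarrow X$, $b_i$ and $\gamma_i$ as in Lemma \ref{lemma components}. A general choice of $n+1$ sections of $H$ defines a finite surjective morphism $X\rightarrow\PP^n$, and we let $\pi$ be its composition with $\psi$.

Let $A$ be an ample class on $X$ with $A^n=1$. Then $\psi^*A$ is big of volume one, so $\mathfrak{M}(\gamma_i)\leq(A\cdot\psi_*\gamma_i)^{\frac{n}{n-1}}$. Summing (\ref{eq irreducible}) over $i$, we obtain
$$b\leq\frac{1}{n!}\sum_i(A\cdot\psi_*\gamma_i)^{\frac{n}{n-1}}+\tau\sum_iH\cdot\psi_*\gamma_i
\leq\frac{(A\cdot\gamma)^{\frac{n}{n-1}}}{n!}+\tau H\cdot\gamma.$$
The infimum over $A$ gives (\ref{eq main}).

Next replace $\gamma$ by $m\gamma$. The last term is $O(m)$, so it does not contribute to the mobility. Hence
$$\mob(\gamma)\leq(A\cdot\gamma)_+^{\frac{n}{n-1}}$$
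for every integral class $\gamma$; this is trivial when $\gamma$ is not pseudo-effective. Both sides are continuous and homogeneous, so the inequality holds on $N_1(X,\mathbb{R})$. Thus $\mob\leq\hvol$, and (A) and (B) give the opposite inequality.
\end{proof}

\begin{corollary}
Let $X$ be an $n$-dimensional projective variety. For $\gamma_1,\gamma_2\in\overline{NE}$ we have
$$\mob(\gamma_1+\gamma_2)^{\frac{n-1}{n}}\geq\mob(\gamma_1)^{\frac{n-1}{n}}+\mob(\gamma_2)^{\frac{n-1}{n}}.$$
\end{corollary}

\begin{proof}
On $\overline{NE}$, the function $\hvol^{\frac{n-1}{n}}$ is an infimum of linear functions.
\end{proof}

\begin{remark}
Let $X$ be smooth. The results which \cite{LX19} derives from the conjecture $\mob(A^{n-1})=A^n$ are now unconditional. For example, in the interior of the movable cone, $\mathfrak{M}$ equals the variant of the mobility in which only sums of irreducible movable curves are allowed. It is also shown there that $\hvol$ equals the weighted mobility, so the weighted and unweighted mobilities of a curve class agree.
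\end{remark}

\subsection{Volume characterization for divisors}

\begin{proof}[Proof of Theorem \ref{thm divisor}]
Put $\delta_b(\alpha)=\inf_{\gamma\in\mathcal{M}_b}(\alpha\cdot\gamma)_+$, and fix a very ample divisor $H$. We first show that
\begin{equation}
\label{eq liminf}
\liminf_{b\rightarrow\infty}\frac{\delta_b(\alpha)^n}{(n!\,b)^{n-1}}\geq\vol(\alpha).
\end{equation}
We may assume that $\alpha$ is big. Choose $c>0$ such that $c\alpha-H$ is pseudo-effective. Then $H\cdot\gamma\leq c\,\alpha\cdot\gamma$ for every $\gamma\in\mathcal{M}_b$, and (\ref{eq irreducible}) gives
$$b\leq\frac{\delta_b(\alpha)^{\frac{n}{n-1}}}{n!\,\vol(\alpha)^{\frac{1}{n-1}}}+c\tau\,\delta_b(\alpha).$$
It follows that $\delta_b(\alpha)\rightarrow\infty$. The last term is then of lower order, which proves (\ref{eq liminf}).

For the opposite inequality we follow \cite{Xia15}. Assume first that $\alpha$ is big and rational. By Fujita approximation and the orthogonality estimate (see \cite{BDPP13} and Section 11.4 of \cite{Laz04}), there are modifications $\psi:X'\rightarrow X$ with $X'$ smooth projective, and decompositions $\psi^*\alpha=A+E$ into ample and effective $\mathbb{Q}$-divisors, such that $A^n$ is arbitrarily close to $\vol(\alpha)$ and $A^{n-1}\cdot E$ is arbitrarily small. Given $\varepsilon>0$, we can therefore arrange that
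$$\frac{(\psi^*\alpha\cdot A^{n-1})^n}{(A^n)^{n-1}}\leq\vol(\alpha)+\varepsilon.$$
This inequality is unchanged when we replace $A$ by a very ample multiple, and we do so.

Let $l_b$ be the least positive integer with $h^0(X',l_bA)\geq b+n$. Then $l_b^nA^n\sim n!\,b$. By Lemma \ref{lemma linear}, the class $\psi_*\big((l_bA)^{n-1}\big)$ lies in $\mathcal{M}_b$. Hence
$$\limsup_{b\rightarrow\infty}\frac{\delta_b(\alpha)^n}{(n!\,b)^{n-1}}\leq\frac{(\psi^*\alpha\cdot A^{n-1})^n}{(A^n)^{n-1}}\leq\vol(\alpha)+\varepsilon.$$

Now let $\alpha$ be arbitrary. If $\alpha'-\alpha$ is ample, then $\delta_b(\alpha)\leq\delta_b(\alpha')$. So it suffices to find such $\alpha'$ which are big and rational, with volume arbitrarily close to $\vol(\alpha)$. Let $t_0\geq0$ be the least number such that $\alpha+t_0H$ is pseudo-effective. Then $\vol(\alpha+t_0H)=\vol(\alpha)$, and by continuity we may take for $\alpha'$ the sum of $\alpha+t_0H$ and a suitable small ample class.
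\end{proof}

\subsection{Curves in projective space}

\begin{proof}[Proof of Theorem \ref{thm projective}]
Put
$$\Phi(y)=\frac{(y+\tau)^n}{n!\,y^{n-1}},\qquad\kappa=d^{\frac{1}{n-1}}.$$
The function $\Phi$ is increasing for $y\geq(n-1)\tau$. Since $\kappa\geq(n+1)!$, we have $\Phi(\kappa)\geq\kappa/n!\geq n+1$. We want to show $\mc(d\ell)\leq d\,\Phi(\kappa)$. By Lemma \ref{lemma components}, it is enough to prove $b\leq e\,\Phi(\kappa)$ for every $b$-connecting family of curves of degree $e\leq d$.

This is clear if $b=1$. For $b\geq2$, let $\mu$ be given by Proposition \ref{prop connecting}, with $\pi$ the identity. Since $\mathfrak{M}(e\ell)=e^{\frac{n}{n-1}}$, we have $\mu/e\leq\kappa$. If $\mu/e\leq(n-1)\tau$, the first inequality in (\ref{eq two bounds}) gives
$$\frac be\leq\frac{(n-1)\tau}{n!}+\tau\leq n+1\leq\Phi(\kappa).$$
Otherwise the second one gives $b/e\leq\Phi(\mu/e)\leq\Phi(\kappa)$. This proves the first assertion.

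Together with Lemma \ref{lemma linear}, it shows that for $k\geq(n+1)!$,
$$\binom{k+n}{n}-n\leq\mc(k^{n-1}\ell)\leq\frac{(k+\tau)^n}{n!}.$$
The two bounds differ by $O(k^{n-2})$.
\end{proof}

\section{Further discussions}

\subsection{Cycles of higher dimension}

We pass from $k$-cycles to curves by cutting with divisors through the same points. A lower bound for the mobility of the intersection with a nef divisor was announced by W.-C. Chen \cite{Che17}. We only need the following simple form of this idea.

\begin{lemma}
\label{lemma cut}
Let $\alpha$ be an integral class of $k$-cycles on $X$ with $2\leq k<n$, and let $D$ be very ample. Then
$$\mc(\alpha\cdot D)\geq\min\big(\mc(\alpha),\,h^0(X,D)-n\big).$$
\end{lemma}

\begin{proof}
Let $b$ be the right hand side, which we may assume positive. Take $b$ general points and an effective cycle $Z$ of class $\alpha$ through them. By Lemma \ref{lemma linear}, a general member $D'$ of $|D|$ through these points contains no component of $Z$. Then $Z\cdot D'$ is an effective cycle with support $\operatorname{Supp}(Z)\cap D'$, and this set contains the $b$ points.
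\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cycles}]
By homogeneity and continuity, we may assume that $\alpha$ is integral and the $A_i$ are very ample. We may also assume $\mob(\alpha)>0$. Put $b_m=\mc(m\alpha)$, and let $m$ tend to infinity along a sequence for which
$$n!\,b_m\sim\mob(\alpha)\,m^{\frac{n}{n-k}}.$$
For $i<k$, let $l_i$ be the least positive integer with $h^0(X,l_iA_i)\geq b_m+n$. Then $l_i\sim(n!\,b_m/A_i^n)^{1/n}$. By Lemma \ref{lemma cut}, the curve class
$$\gamma_m=m\alpha\cdot(l_1A_1)\cdots(l_{k-1}A_{k-1})$$
satisfies $\mc(\gamma_m)\geq b_m$. Applying (\ref{eq main}) with $H=A_k$, we get
$$b_m\leq\frac{(A_k\cdot\gamma_m)^{\frac{n}{n-1}}}{n!\,(A_k^n)^{\frac{1}{n-1}}}+\tau A_k\cdot\gamma_m.$$
As $b_m\rightarrow\infty$, this implies
$$A_k\cdot\gamma_m\geq(1-o(1))\,(n!\,b_m)^{\frac{n-1}{n}}(A_k^n)^{\frac1n}.$$
Dividing by $ml_1\cdots l_{k-1}$, we obtain
$$\alpha\cdot A_1\cdots A_k\geq(1-o(1))\,\frac{(n!\,b_m)^{\frac{n-k}{n}}}{m}\prod_{i=1}^k(A_i^n)^{\frac1n},$$
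and the first assertion follows in the limit.

Now let $A$ be ample. Taking $\alpha=A^{n-k}$ and $A_i=A$ gives $\mob(A^{n-k})\leq A^n$, and (A) gives the opposite inequality. The equality extends to nef classes by continuity.
\end{proof}

\begin{remark}
The last argument also gives $\mob(B^{n-k}+\zeta)=B^n$ whenever $B$ is nef and big, $\zeta$ is pseudo-effective and $B^k\cdot\zeta=0$. On $\PP^n$, Theorem \ref{thm cycles} and the complete intersection examples show that, for $1\leq c<n$, the least degree of an effective cycle of codimension $c$ through $b$ general points is $(1+o(1))(n!\,b)^{c/n}$.
\end{remark}

\subsection{Remaining questions}

Three points are not settled by our arguments. Theorem \ref{thm projective} determines $\mc(k^{n-1}\ell)$ only up to $O(k^{n-2})$, and we do not obtain its exact value in all dimensions. For $1<k<n-1$, we compute the mobility only for classes of the form in the last remark; for other classes Theorem \ref{thm cycles} is an upper bound. Finally, although the proof passes through characteristic $p$, it does not give Theorem \ref{thm main} over fields of positive characteristic, because the sections of the normal bundle in Proposition \ref{prop connecting} come from generic smoothness.

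\end{document}
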